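\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The $q$-deformed master field]{The master field of $q$-deformed Yang--Mills theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Wilson loops in $q$-deformed two-dimensional Yang--Mills theory have a large $N$ limit, for every link diagram on every closed oriented surface and all positive values of the couplings. The limit factorizes over components and satisfies a finite difference Makeenko--Migdal equation. In positive genus it vanishes on essential loops, and on the other loops it is computed in the universal cover. We also find the 't~Hooft limit of the normalized traces of link operators on $SU(N)$ level $k$ conformal blocks in genus at least two, and show that curve operators converge to independent Gaussians.
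\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g$, and let $A,\gamma>0$. For $N\geq1$, put $q:=e^{\gamma/N}$ and $t:=q^N=e^\gamma$. Replacing $U(N)$ by $U_q(\mathfrak{gl}_N)$ in two-dimensional Yang--Mills theory produces the {\em $q$-deformed Yang--Mills theory} of \cite{BR,AOSV}. Its partition function is
\[
\sum_\lambda d_\lambda^{2-2g}e^{-A\Omega_\lambda/2N},
\]
where $\lambda$ runs over dominant weights, $d_\lambda$ is the quantum dimension and $\Omega_\lambda$ is the Casimir eigenvalue. The theory attaches a {\em Wilson loop expectation} $\langle D\rangle$ to each oriented link diagram $D$ on $\Sigma$ whose faces are given areas with sum $A$; see section~\ref{sface}. In this paper we solve the {\em master field problem} for this theory, which is to prove that these expectations have a limit as $N\to\infty$ and to determine it.

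For the undeformed theory, the problem was posed by Singer \cite{S}. It was solved on the plane in \cite{L1,AS}, on the sphere in \cite{DN} (see also \cite{H}), and on the torus in \cite{DL}. Higher genus was settled by Dahlqvist \cite{D}, using work of Magee \cite{M} and a face model formula of L\'evy \cite{L2}. Much less was known after deformation. In the physics literature, the partition function of the sphere was analyzed at large $N$ in \cite{ABMS}, and \cite{HRT} gives a chiral $1/N$ expansion covering Wilson loops without crossings. To our knowledge, the limit for general loops with crossings was not known to exist on any closed surface. The classical proofs do not carry over directly. There are no longer unitary holonomies to integrate or to provide a priori bounds, and the differential equation used to shrink the faces of a loop turns into a difference equation.

Our main result is Theorem~\ref{main}. If $D$ has components $K_1,\dots,K_\ell$, and $[N]$ is the quantum integer, then
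\[
\lim_{N\to\infty}[N]^{-\ell}\langle D\rangle=\Phi(K_1)\cdots\Phi(K_\ell)
\]
for a function $\Phi$ of knot diagrams with areas. The proof gives a finite algorithm expressing $\Phi(K)$ as a sum of integrals against two probability measures $\nu^\pm$. On the sphere, these come from a logarithmic energy problem. In positive genus they are point masses, and
\[
\Phi_\Sigma(K)=
\begin{cases}
\Phi_{\R^2}(\widetilde K)&\text{if $K$ lifts to a loop $\widetilde K$ in the universal cover,}\\
0&\text{otherwise.}
\end{cases}
\]
More precisely, $\langle D\rangle=O(N^{c})$ when $D$ has $c$ null-homotopic components. The planar function $\Phi_{\R^2}$ reduces to the lowest coefficient of the HOMFLY-PT polynomial when all areas are zero.

The method also applies at roots of unity, where the theory becomes $SU(N)$ Chern--Simons theory on $\Sigma\times S^1$. A link in $\Sigma\times[0,1]$ then defines an operator on the space of level $k$ conformal blocks. Traces of such operators have been studied as $k\to\infty$ with $N$ fixed, for example in \cite{A}. In section~\ref{sroots}, we find their limit for $g\geq2$ when $N$ and $k$ grow proportionally. We deduce that the operators of non-isotopic simple closed curves converge in moments to independent complex Gaussians, even when the curves intersect. This is an analog for conformal blocks of the theorem of Diaconis and Shahshahani \cite{DS} on traces of random unitary matrices.

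The proofs have two main steps. First, we move the areas onto the strands, where they become real powers of a ``dot''. Dots and closed bubbles can be slid around using the relations of the affine HOMFLY-PT skein category \cite{B}, in the form developed by Brundan, Savage and Webster \cite[\S\S2--5]{BSW}. We extend those relations from Laurent polynomials to smooth functions, and use them to replace any diagram by nearly geodesic ones. Second, for nearly geodesic diagrams, the Gauss--Bonnet theorem bounds each term of the state sum separately. This short estimate takes the place of the surface expansions and Dehn's algorithm in \cite{M,D}.

We do not solve the energy problem on the sphere in closed form; see \cite{ABMS} for a saddle point analysis. At roots of unity, we do not treat links that wind around the factor $S^1$.

\section{The face model}\label{sface}

Until section~\ref{sroots}, $q$ and $t$ are as in the introduction, and $\Sigma$ is either a closed oriented surface or the plane. Let $z:=q-q^{-1}$ and $[m]:=(q^m-q^{-m})/z$, so that
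\begin{equation}\label{zN}
z=(t-t^{-1})[N]^{-1},\qquad [N]\asymp N.
\end{equation}
A {\em weight} is a weakly decreasing $\lambda\in\Z^N$. Put $h_i:=\lambda_i+\frac{N+1}2-i$, $\|\lambda\|:=\max_i|\lambda_i|$ and
\[
d_\lambda:=\prod_{i<j}\frac{[h_i-h_j]}{[j-i]}\geq1,\qquad
\Omega_\lambda:=\sum_i\lambda_i^2+\sum_{i<j}(\lambda_i-\lambda_j).
\]
We write $\lambda\nearrow\mu$ if both are weights and $\mu=\lambda+\eps_i$ for some $i$. In that case we set
\[
x(\lambda,\mu):=q^{\Omega_\mu-\Omega_\lambda}=q^{2h_i+1},
\]
where $h_i$ is computed from $\lambda$.

A {\em diagram} is an oriented link diagram on $\Sigma$. Its {\em faces} are the components of its complement, and $\chi(f)$ is the Euler characteristic of the face $f$. A {\em state} assigns a weight $\lambda_f$ to each face, so that $\lambda\nearrow\mu$ whenever $\lambda$ is on the right of an edge and $\mu$ is on its left. In the plane, the unbounded face must have weight $0$. We abbreviate $d_{\lambda_f}$ to $d_f$.

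Draw a crossing $v$ with both strands pointing upward. In a given state, denote the weights to its right, below it, above it and to its left by $\lambda,\mu,\mu'$ and $\kappa$, respectively. Let $x_1:=x(\lambda,\mu)$ and $x_2:=x(\mu,\kappa)$. Then $x_2/x_1=q^{2r}$ for a non-zero integer $r$. According to the sign of the crossing, set
\begin{equation}\label{R}
R_v:=\begin{cases}q^{\pm r}/[r]&\text{if }\mu=\mu',\\ \sqrt{1-[r]^{-2}}&\text{if }\mu\neq\mu',\end{cases}
\qquad\quad
R_v':=R_v\sqrt{\frac{d_\lambda d_\kappa}{d_\mu d_{\mu'}}}.
\end{equation}
For a state $s$, let
\begin{equation}\label{w}
w(s):=\prod_f d_f^{\chi(f)}\prod_v\frac{R_v}{\sqrt{d_\mu d_{\mu'}}}.
\end{equation}

\begin{definition}
An {\em area} for $D$ is a locally finite collection of real point masses in its faces. When $\Sigma$ is closed, we require the total mass to be $A>0$. Writing $a_f$ for the mass in the face $f$, we set
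\begin{equation}\label{Z}
Z(D):=\sum_s w(s)\prod_f e^{-a_f\Omega_{\lambda_f}/2N},\qquad
\langle D\rangle:=Z(D)/Z(\varnothing).
\end{equation}
The unbounded face of a planar diagram is omitted from all products.
\end{definition}

The weights in a state are a bounded distance apart and $A>0$, so the sum converges absolutely. It is Turaev's shadow state sum \cite{T1}, \cite[Chapter X]{T2} for the vector representation, with the Yang--Mills factor inserted for each face. The $R_v$ are the matrix entries of the braiding in the seminormal basis \cite{W1}. We use the standard fact that such a state sum is unchanged by a Reidemeister move of type II or III, and is multiplied by $t^{\pm1}$ when a curl of sign $\pm$ is added. This holds even if the weights of all faces meeting the boundary of the disc containing the move are held fixed.

The following measures are $q$-analogs of Kerov's transition measures \cite{K}:
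\[
\nu^+_\lambda:=\sum_{\lambda\nearrow\mu}\frac{d_\mu}{[N]d_\lambda}\,\delta_{x(\lambda,\mu)},\qquad
\nu^-_\lambda:=\sum_{\mu\nearrow\lambda}\frac{d_\mu}{[N]d_\lambda}\,\delta_{x(\mu,\lambda)}.
\]
In particular, $\nu_0^\pm=\delta_{t^{\pm1}}$. Let $G_\lambda(u):=\prod_i(u-q^{2h_i-1})/(u-q^{2h_i+1})$. Expanding in partial fractions gives
\begin{equation}\label{G}
G_\lambda(u)^{\pm1}=1+(1-t^{\mp2})\int\frac{x}{u-x}\,d\nu_\lambda^\pm(x).
\end{equation}
Putting $u=0$ shows that $\nu_\lambda^\pm$ are probability measures.

\begin{lemma}\label{Rbound}
We have that $|R_v|\leq q^{|r|}$ and $|R_v'|\leq q^{|r|}$.
\end{lemma}

\begin{proof}
The first bound holds because $|[r]|\geq1$. If $\mu\neq\mu'$, the formula for $d_\lambda$ gives $d_\lambda d_\kappa/d_\mu d_{\mu'}=[r]^2/[r-1][r+1]$. Since $[r-1][r+1]=[r]^2-1$, we get $R_v'=1$.

Suppose that $\mu=\mu'$. The point $x_1$ is a simple zero of $G_\mu$, so $G_\mu'(x_1)$ times the residue of $G_\mu^{-1}$ at $x_1$ equals $1$. Compute both factors from (\ref{G}), using $x_1x_2/(x_1-x_2)^2=z^{-2}[r]^{-2}$. The result is
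\[
\sum_{\kappa\,:\,\mu\nearrow\kappa}\frac{d_\lambda d_\kappa}{d_\mu^2[r]^2}=1,
\]
where $r$ depends on $\kappa$. All terms are positive, so each is at most $1$.
\end{proof}

\section{Dots and bubbles}\label{sdots}

A {\em label} is a smooth function $F(x_1,\dots,x_m;\epsilon)$ on $(0,\infty)^m\times[0,1]$ such that $F$ and each of its partial derivatives is bounded by a constant times a power of $\prod_i(x_i+x_i^{-1})$. Labels are closed under products and identification of variables. They are also closed under the divided differences $F[x,y]$ and $F[x,y,y']$ in any one variable, since these are averages of derivatives. We always evaluate at $\epsilon=1/N$. Then $q$ and $z$ are labels, as is any real power of a variable.

\begin{definition}
A {\em decorated diagram} $\D$ consists of a diagram $D$ with an area, finitely many {\em dots} on its edges, finitely many {\em marks} in its faces, each with a sign, and a label $F$ with one variable for each dot and each mark. We define $Z(\D)$ by inserting $F$ into each term of (\ref{Z}) as follows. The variable of a dot is set equal to $x(\lambda,\mu)$, where $\lambda\nearrow\mu$ are the weights on the two sides of its edge. The variable of a mark of sign $\pm$ in the face $f$ is integrated against $\nu^\pm_{\lambda_f}$. Put $\langle\D\rangle:=Z(\D)/Z(\varnothing)$.
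\end{definition}

For Laurent polynomial labels, the next lemma amounts to the dot slides and bubble slides of \cite[\S\S2, 4]{BSW}. We give a direct proof for all labels. Smoothing a crossing always means the oriented smoothing.

\begin{lemma}\label{moves}
The following hold for all $N$, with new labels that do not depend on $N$.
\begin{enumerate}
\item If $\D'$ is obtained from $\D$ by changing a crossing, or by sliding a dot along its strand through a crossing, then
\[
\langle\D\rangle=\langle\D'\rangle+z\langle\D_0\rangle,
\]
where $\D_0$ is obtained by smoothing that crossing. The label of $\D_0$ is $\pm F$ in the first case. In the second it is $\pm x_iF[x_1,x_2]$, where $x_1,x_2$ belong to new dots on the two smoothed arcs, and $i\in\{1,2\}$.
\item A mass $b$ may be moved from the left of an edge to its right if $F$ is multiplied by $x^{-b/2\gamma}$, where $x$ belongs to a new dot on that edge.
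\item A mark may be moved across an edge if a dot is added to that edge and $F$ is replaced by $F+z^2F_1$, for the label $F_1$ given by (\ref{slide}).
\item In a disc containing no dots, marks or masses, Reidemeister moves of types II and III preserve $\langle\D\rangle$, and a curl of sign $\pm$ contributes $t^{\pm1}$.
\item A circle bounding a disc that contains no other strands, marks or masses may be replaced by $[N]$ times a mark. The sign of the mark is $+$ if the disc is on the left of the circle, and $-$ otherwise. The variables of all dots on the circle are set equal to the variable of the mark.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The states of $D_0$ are the states of $D$ with $\mu=\mu'$. Smoothing lowers the total Euler characteristic of the faces carrying this weight by one, so $w_D(s)=R_vw_{D_0}(s)$. For these states, $R_v$ equals $zx_2/(x_2-x_1)$ for a positive crossing and $zx_1/(x_2-x_1)$ for a negative one. These differ by $z$, and sliding a dot exchanges its value between $x_1$ and $x_2$. In the states with $\mu\neq\mu'$, neither operation has any effect. This proves (1).

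Part (2) holds because $e^{-b(\Omega_\mu-\Omega_\lambda)/2N}=x(\lambda,\mu)^{-b/2\gamma}$. Part (4) was recalled in section~\ref{sface}. Part (5) is the definition of $\nu_\lambda^\pm$, since deleting the circle raises the Euler characteristic of the surrounding face by one.

(3) Suppose that $\lambda\nearrow\mu$, and let $x:=x(\lambda,\mu)$. Then
\[
\frac{G_\mu(u)}{G_\lambda(u)}=1+\frac{z^2ux}{(u-q^2x)(u-q^{-2}x)},\qquad
\frac{G_\lambda(u)}{G_\mu(u)}=1-\frac{z^2ux}{(u-x)^2}.
\]
So, for either ordering $(\alpha,\beta)$ of $\lambda$ and $\mu$ and either sign, we have
\[
G_\alpha^{\pm1}=G_\beta^{\pm1}\Big(1+\frac{\eta z^2ux}{(u-y)(u-y')}\Big),
\]
where $(\eta,y,y')$ is $(1,q^2x,q^{-2}x)$ or $(-1,x,x)$. Multiply by $F(u)/u$ for a polynomial $F$, and sum the residues away from $0$ using (\ref{G}). This gives
\begin{equation}\label{slide}
\int F\,d\nu_\alpha^\pm=\int\bigg(F(\xi)+\eta z^2x\Big(\frac{F[y,y']}{1-t^{\mp2}}+\xi F[\xi,y,y']\Big)\bigg)d\nu_\beta^\pm(\xi).
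\end{equation}
Both sides involve only finitely many derivatives of $F$ at finitely many points. By interpolation, the identity holds for all smooth $F$.
\end{proof}

\section{Straightening}\label{sstraight}

At a crossing drawn upward, we call the left and right corners {\em lateral}, and the other two {\em vertical}.

\begin{definition}
A diagram on a closed surface is {\em taut} if there are numbers $\theta_v\in[0,1]$, one for each crossing, such that every face $f$ satisfies
\begin{equation}\label{sigma}
\sigma_f:=-\chi(f)+\sum_{\text{lateral}}\frac{\theta_v}2+\sum_{\text{vertical}}\frac{1-\theta_v}2\geq0.
\end{equation}
The sums are over the corners of $f$. A diagram is {\em reduced} if it is empty, or if it is taut and all of its components are essential, i.e., not null-homotopic.
\end{definition}

Each crossing contributes $1$ in total to these sums, so $\sum_f\sigma_f=2g-2$. If the strands are geodesics for a Riemannian metric and $\pi\theta_v$ is the angle between the two oriented strands at $v$, then the Gauss--Bonnet theorem says that $-2\pi\sigma_f$ is the integral of the curvature over $f$.

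Now forget which strand passes over at each crossing. A {\em reduction} of the resulting multicurve is an isotopy, a move of type I or II that removes crossings, a move of type III, or the deletion of a circle bounding an empty disc. We need a theorem of Steinitz and Ringel; see \cite[Lemma 1.6]{HS} and \cite[\S\S2.1, 3]{CM}. It says that the part of a multicurve inside a strictly convex disc can be reduced, fixing its endpoints, so that all closed components disappear and all arcs become geodesic chords. We call this {\em straightening in the disc}. Arbitrarily small perturbations, needed to keep curves generic and transverse to the boundaries of discs, will be made without comment. The minimization in the next proof is modelled on \cite{GS}.

\begin{lemma}\label{curves}
Every multicurve on $\Sigma$ can be carried to a reduced one by finitely many reductions. On the sphere or the plane, it can be carried to the empty one.
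\end{lemma}

\begin{proof}
On the sphere or the plane, the whole multicurve lies in a disc. So assume that $g\geq1$, and fix a metric of constant curvature $0$ or $-1$. Choose $r_0>0$ so that balls of radius at most $3r_0$ are embedded and strictly convex.

Among the piecewise smooth multicurves that can be reached by reductions, choose a sequence $D_j$ whose lengths tend to the infimum. Choose it with a constant number of components, as small as possible. We may assume that this number is not zero. For large $j$, every component has length at least $r_0$, as otherwise it could be deleted by straightening in a ball. After passing to a subsequence, the components, parametrized at constant speed, converge uniformly.

Consider a subarc of $D_j$ of length $r\leq r_0$ whose ends are at distance $r'$. Straightening in a ball containing it shortens $D_j$ by at least $r-r'$. Hence $r-r'\to0$ uniformly, and the limit curves are closed geodesics. In particular, all components of $D_j$ are essential for large $j$.

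Next we make the total turning of $D_j$ small. The union $\Gamma$ of the limit geodesics is a finite graph, which we subdivide so that its edges are short. Take small disjoint balls $B_p$ around its vertices. For each edge $e$, take a thin strictly convex disc $B_e$ meeting $\Gamma$ in a segment of $e$ whose ends lie inside the two adjacent balls. We arrange that the $B_e$ are pairwise disjoint and that each meets only these two balls.

Straighten $D_j$ in every $B_e$. For large $j$, each passage of a limit geodesic along $e$ yields one chord close to $B_e\cap\Gamma$. Every other chord has both ends near the same end of this segment, so it lies inside a ball $B_p$. Now straighten in every $B_p$. The result is a system of geodesic polygons with a bounded number of sides, each side converging to a non-degenerate segment of the corresponding limit geodesic. So the sum of the absolute values of the turning angles tends to $0$.

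Let $\pi\theta_v$ be the crossing angles of this system. By Gauss--Bonnet, $\sigma_f\geq-o(1)$ for every face. The numbers of crossings and components are bounded, so there are only finitely many possibilities for the list of faces, with their corners and Euler characteristics. Pass to a subsequence along which this list is constant and the $\theta_v$ converge. The limiting $\theta_v$ satisfy (\ref{sigma}), so every member of the subsequence is taut.
\end{proof}

Let $\ell(D)$ be the number of components of $D$, and let $c(D)$ be the number of null-homotopic ones.

\begin{theorem}\label{straight}
For every decorated diagram $\D$, there are finitely many reduced decorated diagrams $\D_i$ and integers $p_i$, all independent of $N$, such that
\[
\langle\D\rangle=\sum_i[N]^{p_i}\langle\D_i\rangle,\qquad p_i\leq c(D),\qquad p_i\leq\ell(D)-\ell(D_i).
\]
On the sphere or the plane, all $D_i$ are empty. The label of $\D_i$ depends linearly on that of $\D$, and is obtained from it by the operations in Lemma~\ref{moves}.
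\end{theorem}

\begin{proof}
We use induction on the number of crossings. Take a sequence of reductions as in Lemma~\ref{curves}, and perform them on $\D$ one at a time. For each one, first use Lemma~\ref{moves}(2)--(3) to clear masses and marks from the disc where it takes place. If it deletes a circle, apply (5). Otherwise, use (1) to slide the dots out of the disc and to change the crossings so that it becomes a Reidemeister move, then apply (4).

The main term is finally reduced, and has gained a factor $[N]$ for each of the $c(D)$ deleted circles. Each use of (1) also creates a correction term with fewer crossings than $D$, to which the induction hypothesis applies. By (\ref{zN}), this term comes with an extra factor $[N]^{-1}$. It remains to see that smoothing a crossing raises $\ell$ and $c$ by at most one. This is clear for $\ell$. For $c$, a smoothing either merges two components into one, or splits one component into two, and an essential loop cannot split into two null-homotopic ones.
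\end{proof}

\section{The Gauss--Bonnet estimate}\label{sgb}

\begin{lemma}\label{GB}
Every state $s$ of a taut diagram satisfies
\[
|w(s)|=\prod_fd_f^{-\sigma_f}\prod_v|R_v|^{1-\theta_v}|R_v'|^{\theta_v}.
\]
\end{lemma}

\begin{proof}
Solve (\ref{sigma}) for $\chi(f)$ and substitute into (\ref{w}). Apart from $\prod_fd_f^{-\sigma_f}$, we get one factor for each crossing, namely,
\[
\frac{|R_v|}{\sqrt{d_\mu d_{\mu'}}}\,(d_\lambda d_\kappa)^{\theta_v/2}(d_\mu d_{\mu'})^{(1-\theta_v)/2}
=|R_v|\Big(\frac{d_\lambda d_\kappa}{d_\mu d_{\mu'}}\Big)^{\theta_v/2}.
\]
This equals $|R_v|^{1-\theta_v}|R_v'|^{\theta_v}$ by (\ref{R}).
\end{proof}

As in \cite{D}, we describe a weight $\lambda$ by its median $m:=\lambda_{\lceil N/2\rceil}$ together with two partitions, of total size $n:=\sum_i|\lambda_i-m|$. There are $e^{O(\sqrt n)}$ weights with given $m$ and $n$, uniformly in $N$. At least half of the entries satisfy $|\lambda_i|\geq|m|$. Also
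\[
\sum_{i<j}(\lambda_i-\lambda_j)=\sum_ii(N-i)(\lambda_i-\lambda_{i+1})
\geq\frac N2\sum_i\min(i,N-i)(\lambda_i-\lambda_{i+1})=\frac{Nn}2.
\]
Therefore
\begin{equation}\label{cas}
\Omega_\lambda\geq\tfrac N2(m^2+n),\qquad\|\lambda\|\leq|m|+n.
\end{equation}

\begin{corollary}\label{bounded}
If $g\geq1$ and $\D$ is a taut decorated diagram, then $\langle\D\rangle=O(1)$ as $N\to\infty$.
\end{corollary}

\begin{proof}
Below, $C$ denotes a constant independent of $N$. By Lemma~\ref{moves}(2), we may assume that all of the mass lies in one face. Fix the weight $\lambda$ of that face.

The weight $\lambda$ has at most $n+1$ distinct entries, and crossing an edge increases the number of distinct entries by at most one. So there are at most $(n+C)^C$ states extending $\lambda$. In any of them, the label and the numbers $q^{|r|}$ are bounded by $Ce^{C\|\lambda\|/N}$. By Lemmas~\ref{Rbound} and~\ref{GB}, so is $|w(s)|$, because $d_f\geq1$ and $\sigma_f\geq0$. Now (\ref{cas}) gives
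\[
|Z(\D)|\leq C\sum_{m\in\Z}\sum_{n\geq0}e^{C\sqrt n}(n+C)^Ce^{C(|m|+n)/N-A(m^2+n)/4}.
\]
This is bounded for large $N$. Finally, $Z(\varnothing)\geq1$.
\end{proof}

\section{Limit shapes}\label{sshape}

In this section $\Sigma$ is closed, and $\lambda$ is random with law
\[
\P(\lambda):=d_\lambda^{2-2g}e^{-A\Omega_\lambda/2N}/Z(\varnothing).
\]
Let $\rho_\lambda$ be the indicator function of the union of the intervals of length $1/N$ centered at the points $h_i/N$. It is a probability density bounded by $1$. For compactly supported densities of this kind, put
\[
I(\rho):=\frac A2\int y^2\rho(y)\,dy-\iint\log|\sinh\gamma(y-y')|\,\rho(y)\rho(y')\,dy\,dy'.
\]
The variational argument below is the usual one for discrete log-gases; cf.\ \cite{J}.

\begin{lemma}\label{shape}
There is a constant $L$ such that $\E\big(e^{p\|\lambda\|/N}1_{\|\lambda\|>LN}\big)\to0$ for every $p$. Moreover, $\rho_\lambda$ converges weakly, in probability, to a compactly supported density $\rho$. If $g\geq1$, then $\rho$ is the indicator function of $[-\frac12,\frac12]$. If $g=0$, it is the unique minimizer of $I$.
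\end{lemma}

\begin{proof}
If $g\geq1$, then $\P(\lambda)\leq e^{-A(m^2+n)/4}$ by (\ref{cas}). So $\|\lambda\|$ has an exponential tail, uniformly in $N$, and all of the assertions follow. From now on, let $g=0$.

Draw $\lambda$ as a Young diagram whose rows extend infinitely to the left. Let $\lambda'$ be obtained by removing the lowest box from each of the last $N$ columns. Then $\lambda/\lambda'$ is a horizontal strip of size $N$, so each $\lambda'$ arises from at most $\binom{2N-1}N\leq4^N$ weights. By the Pieri rule, $d_\lambda/d_{\lambda'}$ is at most the quantum dimension of the $N$th symmetric power, which is at most $(4t)^N$. Removing the box in row $i$ and column $j$ lowers $\Omega$ by $2j+N-2i$. Hence $\Omega_\lambda-\Omega_{\lambda'}\geq N(2\lambda_1-3N)$, and
\[
\P(\lambda_1\geq yN)\leq\big(64t^2e^{A(3/2-y)}\big)^N.
\]
The same holds for $-\lambda_N$, by the symmetry $\lambda\mapsto(-\lambda_N,\dots,-\lambda_1)$. This proves the first assertion.

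The function $\phi(y):=\log|\sinh(\gamma y/N)|$ satisfies $|\phi''(y)|\leq y^{-2}$, and $\phi(y)-\log|y|$ has second derivative bounded uniformly in $N$. So averaging over the intervals that define $\rho_\lambda$ changes $\phi(h_i-h_j)$ by $O((h_i-h_j)^{-2})$ for $i\neq j$. The sum of these errors is $O(N)$. The terms with $i=j$ do not depend on $\lambda$, and neither does $\Omega_\lambda-\sum_ih_i^2$. Thus, uniformly in $\lambda$,
\begin{equation}\label{ldp}
\log\P(\lambda)=-N^2I(\rho_\lambda)+c_N+O(N)
\end{equation}
for a constant $c_N$.

Let $\mathcal R_M$ be the set of probability densities bounded by $1$ and supported in $[-M,M]$. It is convex and weakly compact. The functional $I$ is continuous on it, because its kernel is locally square integrable. For $b\geq0$ and a non-zero difference $\psi$ of two such densities, we have
\[
-\iint\log\big((y-y')^2+b^2\big)\psi(y)\psi(y')\,dy\,dy'=\int\frac{e^{-b|\xi|}}{|\xi|}|\widehat\psi(\xi)|^2\,d\xi>0.
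\]
By the product formula for $\sinh$, it follows that $I$ is strictly convex. So it has a unique minimizer $\rho_M$ on $\mathcal R_M$.

The quantiles of $\rho_M$ at heights $(i-\frac12)/N$ are at least $1/N$ apart. Rounding them down to the lattice of possible values of $h_i/N$ produces weights with $\rho_\lambda\to\rho_M$, hence, $I(\rho_\lambda)\to I(\rho_M)$. On the other hand, only $e^{O(N)}$ weights have $\rho_\lambda\in\mathcal R_M$. Using (\ref{ldp}) and the first assertion, we get that $\rho_\lambda\to\rho_M$ in probability for every $M\geq L+1$. In particular, $\rho_M$ does not depend on such $M$.
\end{proof}

Suppose that $\|\lambda\|\leq LN$ and $\rho_\lambda\to\rho$. For large $|u|$, the function $G_\lambda(u)$ converges to
\[
G(u):=\exp\bigg(2\gamma\int\frac{e^{2\gamma y}}{u-e^{2\gamma y}}\,\rho(y)\,dy\bigg).
\]
The measures $\nu^\pm_\lambda$ are supported in a fixed compact subset of $(0,\infty)$, and their moments converge by (\ref{G}). So they converge to probability measures $\nu^\pm$, characterized by
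\begin{equation}\label{nu}
G(u)^{\pm1}=1+(1-t^{\mp2})\int\frac x{u-x}\,d\nu^\pm(x).
\end{equation}
For $g\geq1$, we have $G(u)=(u-t^{-1})/(u-t)$ and $\nu^\pm=\delta_{t^{\pm1}}$. For the plane, we also set $\nu^\pm:=\delta_{t^{\pm1}}$. Lemma~\ref{shape} and the growth condition on labels now give:

\begin{corollary}\label{empty}
If $\D$ has no strands, then $\langle\D\rangle$ converges to the integral of $F(\,\cdot\,;0)$ against the product of the measures $\nu^\pm$, one for each mark.
\end{corollary}

\section{The master field}\label{smaster}

For a crossing $v$, let $\vartheta_v$ consist of a mass $+1$ in each lateral corner of $v$ and a mass $-1$ in each vertical corner. When we pass to a component of a diagram, or smooth a crossing, the masses stay where they are.

\begin{theorem}\label{main}
Let $\Sigma$ be a closed oriented surface or the plane. Let $D$ be a diagram on $\Sigma$ with area $a$ and components $K_1,\dots,K_\ell$.
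\begin{enumerate}
\item The limit $\Phi(D):=\lim_{N\to\infty}[N]^{-\ell}\langle D\rangle$ exists. It is a finite sum of integrals of the labels from Theorem~\ref{straight} against products of the measures $\nu^\pm$.
\item We have that $\Phi(D)=\Phi(K_1)\cdots\Phi(K_\ell)$.
\item If $v$ is a positive crossing of a knot diagram $K$, and its smoothing has components $K'$ and $K''$, then
\begin{equation}\label{MM}
\Phi(K;a)-\Phi(K;a+2\gamma\vartheta_v)=(t-t^{-1})\,\Phi(K';a)\,\Phi(K'';a).
\end{equation}
\item If $\Sigma$ is closed of genus $g\geq1$, then $\langle D\rangle=O(N^{c(D)})$. In particular, $\Phi(K)=0$ for an essential knot diagram $K$. If $K$ is null-homotopic, then $\Phi(K)$ is the planar limit for a lift $\widetilde K$ of $K$ to the universal cover, with the lifted area.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove (1), (2) and (4) for all decorated diagrams. By Theorem~\ref{straight} and Corollaries~\ref{bounded} and~\ref{empty}, we have $\langle\D\rangle=O(N^{c(D)})$. After division by $[N]^{\ell(D)}$, every term with $p_i<\ell(D)$ tends to zero. The remaining terms have $D_i$ empty, so they converge by Corollary~\ref{empty}. This proves (1) and the first two assertions of (4).

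Multiplication, identification of variables and divided differences are continuous operations on smooth functions. So $\Phi(\D)$ is the value on $F(\,\cdot\,;0)$ of a compactly supported distribution. We denote it by $T_K$ when $\D$ is a single knot diagram $K$ with dots and no marks.

Passing to the limit in Lemma~\ref{moves} gives rules for $\Phi$. Parts (2) and (4) of that lemma are unchanged. In (3), the correction $z^2F_1$ disappears, and in (5), the factor $[N]$ disappears. Part (1) becomes
\begin{equation}\label{limit}
\Phi(\D)-\Phi(\D')=\begin{cases}(t-t^{-1})\Phi(\D_0)&\text{at a crossing of a component with itself,}\\0&\text{at a crossing of different components.}\end{cases}
\end{equation}

Let $\Psi(\D)$ be the value on $F(\,\cdot\,;0)$ of the tensor product of the distributions $T_K$, one for each component, and the measures $\nu^\pm$, one for each mark. We show that $\Phi=\Psi$ by induction on the number of crossings. They agree on reduced diagrams: both vanish if there is a component, and otherwise Corollary~\ref{empty} applies.

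Any of the moves on $\D$ restricts to a move of the same kind, or to an isotopy, on each component. So $\Psi$ obeys the rules just listed, except possibly for the first case of (\ref{limit}). In that case, the rule for $T_K$ has a correction term given by the distribution of the smoothing $K'\cup K''$. This is $T_{K'}\otimes T_{K''}$ by induction, so $\Psi$ obeys this rule too. Now follow the reductions in the proof of Theorem~\ref{straight}. All correction terms have fewer crossings, so they cancel in $\Phi-\Psi$, and the final diagram is reduced. Hence $\Phi(\D)=\Psi(\D)$, proving (2).

To finish the proof of (4), define $\widetilde\Psi$ in the same way as $\Psi$, replacing $T_K$ by the planar distribution $T_{\widetilde K}$ if $K$ is null-homotopic, and by zero otherwise. The measures $\nu^\pm$ for $\Sigma$ and for the plane coincide, so $\widetilde\Psi=\Phi$ on reduced diagrams. By the argument just given, it suffices to check that $\widetilde\Psi$ obeys the rules.

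Each arc of a null-homotopic $K$ has exactly one lift in $\widetilde K$. So a Reidemeister move lifts to a move of the same type or to isotopies, and a curl or an empty circle lifts to a curl or an empty circle. A mass crossing $K$ lifts to exactly one mass crossing $\widetilde K$. It remains to consider (\ref{limit}) at a self-crossing of $K$. There are three cases.
\begin{itemize}
\item If $K$ is null-homotopic and the crossing lifts to a crossing of $\widetilde K$, then the two pieces of the smoothing of $\widetilde K$ are lifts of $K'$ and $K''$. The rule follows from (\ref{limit}) and the factorization in the plane.
\item If $K$ is null-homotopic and the crossing does not lift, then the move has no effect on $\widetilde K$. Also $K'$ and $K''$ are essential, so both sides vanish.
\item If $K$ is essential, then so is one of $K'$ and $K''$, and again both sides vanish.
\end{itemize}

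Finally, adding $2\gamma\vartheta_v$ to the area multiplies the contribution of a state by $q^{\Omega_\mu+\Omega_{\mu'}-\Omega_\lambda-\Omega_\kappa}$. This is $q^{-2r}$ if $\mu=\mu'$, and $1$ otherwise. By (\ref{R}), the effect is to make the crossing negative. So (3) follows from (\ref{limit}) and (2).
\end{proof}

\begin{remark}
A simple loop on the sphere with area $b$ on its left has $\Phi=\int x^{-b/2\gamma}\,d\nu^+(x)$. In the plane, a simple loop enclosing area $b$ has $\Phi=e^{-b/2}$. For a planar loop with one positive inward curl, where the curl has area $b$ and the other bounded face has area $b'$, a single dot slide gives
\[
\Phi=e^{-b-b'/2}\Big(e^\gamma-b\,\frac{\sinh\gamma}\gamma\Big).
\]
As $\gamma\to0$, this tends to the classical value $e^{-b-b'/2}(1-b)$ from \cite{L1}. Similarly, on dividing (\ref{MM}) by $2\gamma$ and letting $\gamma\to0$, one formally recovers the Makeenko--Migdal equation.
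\end{remark}

\section{Roots of unity}\label{sroots}

Now let $g\geq2$, $q:=e^{i\pi/(N+k)}$ and $t:=q^N$. All limits in this section are taken as
\[
N,k\to\infty,\qquad N/(N+k)\to\tau\in(0,1).
\]
Then (\ref{zN}) still holds, and $t\to e^{i\pi\tau}$. The simple objects of the modular category of $SU(N)$ at level $k$ are the weights with $\lambda_1-\lambda_N\leq k$, taken modulo $(1,\dots,1)$. Their dimensions $d_\lambda\geq1$ are given by the same formula as before. Let $V$ be the vector representation.

A diagram $D$ colored by simple objects, with the blackboard framing, defines an operator $T_D$ on the space of conformal blocks of $\Sigma$. Its normalized trace $\tr T_D$ is the Witten--Reshetikhin--Turaev invariant of the corresponding link in $\Sigma\times S^1$, divided by that of the empty link. Turaev's shadow formula \cite[Chapter X]{T2} states that
\begin{equation}\label{shadow}
\tr T_D=\sum_sw(s)\Big/\sum_\lambda d_\lambda^{2-2g}.
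\end{equation}
Here a state assigns a simple object to each face. It also assigns to each edge an element of a fixed orthonormal basis of $\Hom(\mu,X\otimes\lambda)$, where $X$ is the color of the edge and $\lambda,\mu$ are on its right and left. The number $w(s)$ is given by (\ref{w}), with $R_v$ the corresponding matrix entry of the braiding.

The category is unitary \cite{W2}. Up to phase, $R_v$ and $R_v'$ are entries of the unitary matrices that represent the crossing read upward and read sideways. Hence Lemma~\ref{GB} gives
\begin{equation}\label{unitary}
|w(s)|\leq\prod_fd_f^{-\sigma_f}
\end{equation}
for taut diagrams. There is no area to make the sum over states small, so we need a lower bound on dimensions.

For a simple object $\lambda$, let $k_i:=\lambda_i-\lambda_{i+1}$ for $0<i<N$, and $k_0:=k-\lambda_1+\lambda_N$. Writing $\dist$ for the distance in the cycle $\Z/N$, put
\[
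n(\lambda):=\min_j\sum_ik_i\dist(i,j).
\]

\begin{lemma}\label{dim}
We have that $\displaystyle\log d_\lambda\geq\frac{\pi^2Nk}{8(N+k)^2}\,n(\lambda)$.
\end{lemma}

\begin{proof}
Let $b:=\pi^2/(2(N+k)^2)$. Since $(\log\sin)''\leq-1$, the function
\[
\log d_\lambda+b\sum_{i<j}(\lambda_i-\lambda_j)^2
\]
is concave on the real simplex $\{k_i\geq0\}$. Its vertices are the weights $k\omega_i$ for $0\leq i<N$, where $\omega_0:=0$, and these have dimension $1$. Let $M,M'$ be independent with $\P(M=i)=\P(M'=i)=k_i/k$, so that $\lambda=\E(k\omega_M)$. By Jensen's inequality,
\[
\log d_\lambda\geq bk^2\sum_{i<j}\operatorname{Var}(1_{i\leq M<j})
=\frac{bk^2}2\,\E\big(|M-M'|\,(N-|M-M'|)\big).
\]
The last expectation is at least $\frac N2\E\dist(M,M')$, which is at least $Nn(\lambda)/2k$.
\end{proof}

\begin{lemma}\label{sum}
Fix a diagram, and let its colors vary among the summands of tensor products of boundedly many copies of $V$ and $V^*$. Then $\sum_s(\min_fd_f)^{-1}=O(N)$.
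\end{lemma}

\begin{proof}
Tensoring $\lambda$ with $V$ or $V^*$ moves one unit from some non-zero $k_i$ to an adjacent index. So it produces at most $n(\lambda)+1$ summands, each changing $n(\lambda)$ by at most one. Thus there are at most $(n(\lambda)+C)^C$ states in which a given face carries $\lambda$.

A weight with $n(\lambda)=n$ is determined by a minimizing index $j$ together with two partitions of total size $n$, recording the $k_i$ on the two sides of $j$. So there are at most $Ne^{C\sqrt n}$ of them. Sum over the face at which $d_f$ is least and over its weight. By Lemma~\ref{dim}, the result is at most $CN\sum_ne^{C\sqrt n}(n+C)^Ce^{-\delta n}$ for some $\delta>0$.
\end{proof}

Let $P_K(z,t)$ be the framed HOMFLY-PT polynomial of a planar knot diagram $K$. It is normalized so that the skein relation is $P_+-P_-=zP_0$, a positive curl contributes $t$, and a circle has value $1$. For knots it involves no negative powers of $z$.

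\begin{theorem}\label{CS}
Let $D$ be a diagram on $\Sigma$ with components $K_1,\dots,K_\ell$, all colored by $V$. Then $\tr T_D=O(N^{c(D)})$. If all components are null-homotopic, with lifts $\widetilde K_i$ to the universal cover, then
\[
\lim\,[N]^{-\ell}\tr T_D=\prod_{i=1}^\ell P_{\widetilde K_i}(0,e^{i\pi\tau}).
\]
Otherwise, this limit is zero.
\end{theorem}

\begin{proof}
The denominator in (\ref{shadow}) is at least $N$, because of the objects $k\omega_i$. For a taut diagram, we have $\sum_f\sigma_f=2g-2\geq1$. So (\ref{unitary}) and Lemma~\ref{sum} show that $\tr T_D=O(1)$ in this case.

For any $D$, put $\langle D\rangle:=q^{\operatorname{wr}(D)/N}\tr T_D$, where $\operatorname{wr}$ is the writhe. The prefactor tends to $1$. These numbers satisfy the HOMFLY-PT relations, i.e., parts (1), (4) and (5) of Lemma~\ref{moves} with no dots or masses and with constant labels. Hence Theorem~\ref{straight} holds, with Laurent polynomials in $t$ as labels. The proof of Theorem~\ref{main}(1), (2) and (4) now applies, using the previous paragraph in place of Corollary~\ref{bounded}. In the plane, these relations give $\langle K\rangle=[N]P_K(z,t)$, so the planar limit is $P_K(0,e^{i\pi\tau})$.
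\end{proof}

Essential curves have unnormalized traces of order at most one. For simple curves, we can identify their joint limit.

\begin{theorem}\label{gauss}
Let $\alpha_1,\dots,\alpha_r$ be oriented essential simple closed curves on $\Sigma$, no two of which are isotopic as unoriented curves. Let $T_i$ be the operator of $\alpha_i$ colored by $V$. If $W$ is a word in which $T_i$ occurs $a_i$ times and $T_i^*$ occurs $b_i$ times, then
\[
\lim\,\tr W=\prod_{i=1}^r\delta_{a_i,b_i}\,a_i!\,.
\]
That is, $T_1,\dots,T_r$ converge in $*$-moments to commuting, independent, standard complex Gaussian variables.
\end{theorem}

\begin{proof}
The adjoint $T_i^*$ is the operator of the reversed curve, and it commutes with $T_i$. So $W=T_D$ for a stack $D$ of simple curves. Interchanging adjacent letters with indices $i\neq j$ amounts to changing some crossings between a copy of $\alpha_i^{\pm1}$ and a copy of $\alpha_j^{\pm1}$. Smoothing such a crossing merges them into one component. It is essential, as otherwise $\alpha_i$ and $\alpha_j$ would be freely homotopic up to orientation, hence, isotopic. By Theorem~\ref{CS}, each interchange alters $\tr W$ by $O(z)=O(1/N)$. So we may assume that $W=\prod_iT_i^{a_i}(T_i^*)^{b_i}$.

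Decompose each $V^{\otimes a_i}\otimes(V^*)^{\otimes b_i}$ into simple objects. For large $N$ and $k$, the number of summands is bounded, and the trivial object has multiplicity $\delta_{a_i,b_i}a_i!$. Any other summand $X$ is given by a non-empty pair of partitions of bounded total size $p$. The product for $d_X$ then telescopes to give $d_X\asymp N^p$. So it suffices to show that $\tr T_{D'}\to0$ when $D'$ is a non-empty stack of distinct curves $\alpha_i$, each colored by such an $X$.

Choose a hyperbolic metric, make these curves geodesic, and perturb them to remove triple points. Let $X$ be the color of one of them, and choose a point on it that lies on no other curve. As the perturbation tends to zero, the faces on the two sides of this point have areas bounded away from zero. By Gauss--Bonnet and the limiting argument at the end of the proof of Lemma~\ref{curves}, we may therefore assume that $D'$ is taut and that these faces have $\sigma_f\geq\delta>0$.

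In any state, $X$ is a summand of $\mu\otimes\lambda^*$, where $\lambda$ and $\mu$ are the weights of these faces. So one of them has dimension at least $d_X^{1/2}$. Splitting each exponent in (\ref{unitary}) in half, we get
\[
|w(s)|\leq d_X^{-\delta/4}\prod_fd_f^{-\sigma_f/2}\leq d_X^{-\delta/4}\big(\min_fd_f\big)^{-1}.
\]
By Lemma~\ref{sum} and (\ref{shadow}), we conclude that $\tr T_{D'}=O\big(d_X^{-\delta/4}\big)$, which tends to zero.
\end{proof}

\end{document}
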